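\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{condition}[theorem]{Condition}
\newcommand\E{\operatorname{\mathbb E}}
\renewcommand\P{\operatorname{\mathbb P}}
\newcommand\val{\operatorname{val}}
\newcommand\ex{\operatorname{ex}}
\newcommand\eps{\varepsilon}
\newcommand\pto{\overset{\mathrm p}{\to}}
\newcommand\lz{{\mathtt 0}}
\newcommand\li{{\mathtt i}}
\newcommand\lo{{\mathtt o}}
\newcommand\lk{{\mathtt k}}
\newcommand\cR{\mathcal R}
\newcommand\Din{D_{\mathrm{in}}}

\begin{document}

\title[Optimal vaccination and decycling]{Optimal vaccination and the decycling number of random regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
How many individuals in a random network must be vaccinated to rule out a major outbreak, however infectious the disease, if they are chosen in the best possible way? Asymptotically the answer is the decycling number, the least number of vertices meeting all cycles. We determine the limiting proportion exactly for the random $d$-regular graph, for every sufficiently large fixed $d$. It is given by an explicit variational formula in two real variables. The formula extends to every degree distribution with finite variance, and we prove that it is then a lower bound.
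\end{abstract}

\maketitle

\section{Introduction}

When the contacts in a population are described by a graph, a perfect vaccine acts by deleting vertices. The purpose of a vaccination programme is to break the graph into small pieces with few deletions. Britton, Janson and Martin-L\"of \cite{BJM} computed the critical coverage of four local strategies on random graphs with given degrees. Their comparison raises the question of the least coverage that \emph{any} strategy can achieve.

Janson and Thomason \cite{JT} took up this question. They showed that on sparse binomial and regular random graphs, removing all components of linear size costs asymptotically as much as removing all cycles. The optimal coverage is thus the density of a smallest decycling set (feedback vertex set), and the individuals who can be spared form a largest induced forest. The problem is now also known as network dismantling \cite{BDSZ}.

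In this paper we find the optimal coverage of the random $d$-regular graph exactly, for each fixed $d\ge d_0$. We also prove the corresponding lower bound for general degree distributions.

Counting edges shows that the coverage is at least $(d-2)/(2d-2)$. Bau, Wormald and Zhou \cite{BWZ} proved that this is sharp for $d=3$, conjectured the same for $d=4$, and gave bounds for larger $d$; see also \cite{HW}. For large $d$ the largest induced forest has density $(2+o(1))(\log d)/d$, by Frieze and \L uczak \cite{FL} and Haxell, Pikhurko and Thomason \cite{HPT}. Guggiola and Semerjian \cite{GS} studied the problem by the non-rigorous cavity method. They conjectured a finer expansion for large $d$, which follows from our theorem. To our knowledge, the exact limit has not previously been established for any $d$ where the edge-counting bound fails to be sharp.

The closest earlier result is the determination of the independence number of random regular graphs of large degree by Ding, Sly and Sun \cite{DSS}. We borrow their plan, which comes from the cavity method \cite{MP}, of applying the second moment method to ``frozen'' configurations that represent clusters of solutions. Other borrowed tools are the restriction of a second moment to configurations that are typical in a planted model (see e.g.\ \cite{CP}), its combination with concentration \cite{Frieze}, and interpolation \cite{FrL,BGT,LO}, for which we use the random walk device of Salez \cite{Salez}. Encoding near-forests by letting each vertex point to one edge is also known \cite{Zhou}.

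The main new step is the choice of what to count. Our configurations are not forests: they contain a subdivided cubic graph of linear size, whose cycles are paid for afterwards at half a vertex each. The trees attached to this graph are nearly critical, so small changes have long range, and the second moment requires arguments different from those of \cite{DSS}.

Section \ref{Smodels} fixes the setting. Section \ref{Sresults} explains where the formula comes from, states the theorems and gives examples. Section \ref{Sgw} studies a branching process, which is used in Section \ref{Spf} to prove the theorems.

\section{Models}\label{Smodels}

\subsection{Graphs}
Give vertex $i\in\{1,\dots,n\}$ a set of $d_i$ half-edges, where $N=\sum_id_i$ is even, and pair the half-edges uniformly at random. This is the configuration multigraph $G^*_n$. Conditioned on being simple it becomes the uniform random graph $G_n$ with these degrees. We assume the following.

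\begin{condition}\label{C1}
The proportion of vertices of degree $j$ tends to $p_j$, where $(p_j)$ is a probability distribution with mean $\mu>0$, and $\sum_id_i^2=O(n)$.
\end{condition}

Then $\liminf\P(G_n^*\text{ is simple})>0$ \cite{Simple}. Hence anything that holds for $G_n^*$ with probability tending to one (\emph{whp}) also holds whp for $G_n$, and we give all proofs for $G_n^*$. The \emph{regular case} is $d_i=d$ for all $i$.

\subsection{Epidemic model and vaccination}
We use the epidemic of \cite{BJM}. It starts from a random unvaccinated individual, and each edge between unvaccinated individuals transmits the disease independently with probability $p$. The vaccinated set may depend on the whole graph. We ask that it work for every $p$, or equivalently for $p=1$, when an outbreak is an entire component of the unvaccinated graph.

Call a coverage $v$ \emph{sufficient} if there is a constant $C$ such that whp some set of at most $vn$ vertices can be deleted from $G_n$ so that no component has more than $C$ vertices. Call it \emph{insufficient} if there is $\delta>0$ such that whp every deletion of at most $vn$ vertices leaves a component with at least $\delta n$ vertices.

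The \emph{decycling number} $\nabla(G)$ is the least number of vertices whose deletion leaves a forest. Loops and double edges count as cycles.

\section{Main results}\label{Sresults}

\subsection{General degree distributions}\label{SSheur}
We first motivate the formula; the proofs do not depend on this discussion.

In a graph with few short cycles, one deletion can nearly always remove two independent cycles. So we may allow cycles among the unvaccinated, if each unvaccinated vertex earns $2$ and each surplus edge costs $1$. To count surplus edges, let each unvaccinated vertex \emph{cover} one edge, and charge for the uncovered edges between unvaccinated vertices.

Suppose that $m$ neighbours of a vertex demand that it take care of their edges. It can accept vaccination and earn nothing, or cover one of these edges and pay for the others. Its best earnings are
\[
A(0)=A(1)=2,\qquad A(2)=1,\qquad A(m)=0\quad(m\ge3).
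\]
In turn, it makes a demand along an edge if a demand arriving there would lower its earnings. This happens when it receives one or two demands along its other edges.

Let demands have odds $t$, and weight each unit of earnings by $\lambda$. A vertex of degree $j$ and an edge then have total weights
\begin{align*}
Z_j&=\sum_m\binom jm t^m\lambda^{A(m)}=(1+t)^j+(\lambda^2-1)(1+jt)+(\lambda-1)\binom j2t^2,\\
Z_{\mathrm e}&=1+2t+t^2/\lambda .
\end{align*}
This leads to the definitions
\begin{equation}\label{vstar}
\Phi(t,\lambda)=\sum_jp_j\log Z_j-\frac\mu2\log Z_{\mathrm e},
\qquad
v_*=1-\inf_{t>0,\ \lambda>1}\frac{\Phi(t,\lambda)}{2\log\lambda}.
\end{equation}

\begin{theorem}\label{T1}
Under Condition \ref{C1}, for every $\eps>0$ we have $\nabla(G_n)\ge(v_*-\eps)n$ whp.
\end{theorem}

\subsection{Regular graphs}
In the regular case $\Phi=\log Z_d-\frac d2\log Z_{\mathrm e}$. Our main result is that the bound is then attained.

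\begin{theorem}\label{T2}
There is $d_0$ such that for every fixed $d\ge d_0$ the random $d$-regular graph satisfies
\[
\nabla(G_n)/n\pto v_* .
\]
Moreover, as $d\to\infty$,
\begin{equation}\label{expansion}
1-v_*=\frac{1+\log d+\sqrt{(1+\log d)^2+1}}{d}+O\Bigl(\frac{\log^2d}{d^{3/2}}\Bigr).
\end{equation}
\end{theorem}

\begin{corollary}\label{Cor}
For the random $d$-regular graph with $d\ge d_0$, every coverage $v>v_*$ is sufficient and every coverage $v<v_*$ is insufficient.
\end{corollary}

We have not computed $d_0$. We do not claim that Theorem \ref{T1} is sharp for small or irregular degrees, and we do not determine the optimal coverage for a particular $p<1$.

\subsection{Examples}
For regular graphs with $d\ge3$, taking $t^{d-1}=\lambda^2\to\infty$ in \eqref{vstar} recovers the bound $(d-2)/(2d-2)$. For $d=5$ that bound is $0.375$, while $t=60$, $\lambda=2100$ gives $v_*>0.3785$. For large $d$, \eqref{expansion} gives
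\[
v_*=1-\frac{2\log d}d-\frac2d+O\Bigl(\frac1{d\log d}\Bigr),
\]
which is the expansion conjectured in \cite{GS}.

On a $d$-regular graph with $p=1$, the reproduction numbers in \cite{BJM} show that each of the four strategies studied there can spare a proportion at most $1/(d-1)$. By Rahman \cite{Rahman}, a local rule (a factor of i.i.d.\ on the $d$-regular tree) that leaves only finite components can spare at most $(1+o(1))(\log d)/d$. This is about half of the optimum $1-v_*$.

\section{Preliminaries on a branching process}\label{Sgw}

Here and from Subsection \ref{SSfrozen} on, $d$ is large. The constants in $O(\cdot)$ and $\asymp$ are absolute, and $\sim$ and $o_d(1)$ refer to $d\to\infty$. In contrast, $o(n)$ and whp refer to $n\to\infty$ with $d$ fixed. We write $H$ for entropy and $D(\cdot\|\cdot)$ for relative entropy.

\subsection{Labels and parameters}
A half-edge will carry one of the labels $\lz,\li,\lo,\lk$. In the language of Subsection \ref{SSheur}, these mean no demand, an incoming demand, an outgoing demand, and both. Put $\bar\lz=\lz$, $\bar\li=\lo$, $\bar\lo=\li$, $\bar\lk=\lk$. A \emph{pattern} is a vector $x$ of $d$ labels of one of five types:
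\begin{center}
\begin{tabular}{ll}
type $0$: & all labels are $\lz$;\\
type $1$: & one $\li$, the others $\lo$;\\
type $2$: & two $\lk$, the others $\lo$;\\
type $3$: & three $\lk$, the others $\lz$;\\
type $*$: & at least four $\li$, the others $\lz$.
\end{tabular}
\end{center}
A labelling $\sigma$ of the half-edges of a $d$-regular graph is \emph{frozen} if each vertex has a pattern and the two halves of each edge have labels $s$ and $\bar s$. Let $U=U(\sigma)$ be the set of vertices not of type $*$.

Let $m(x)$ be the number of labels $\li$ or $\lk$ in $x$. Define laws on patterns and labels by
\[
\nu(x)=t^{m(x)}\lambda^{A(m(x))}/Z_d,\qquad
(\pi_\lz,\pi_\li,\pi_\lo,\pi_\lk)=(1,t,t,t^2/\lambda)/Z_{\mathrm e}.
\]
Write $\nu_j$ for the probability of type $j$, and put
\[
L=dt,\qquad u=\nu_0+\nu_1+\nu_2+\nu_3,\qquad w=2u-\nu_3/2 .
\]

\begin{lemma}\label{Lpar}
There are $t$ and $\lambda$, with $2\log d\le L\le2\log d+2$ and $\lambda\asymp\sqrt d$, such that each coordinate has law $\pi$ under $\nu$, and
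\begin{equation}\label{zero}
H(\nu)=\tfrac d2H(\pi),\qquad w=\Phi(t,\lambda)/\log\lambda .
\end{equation}
Furthermore, $w/2$ equals the right side of \eqref{expansion}, and
\[
\nu_0\asymp d^{-1},\quad \nu_1\sim u\sim t,\quad \nu_2\asymp d\pi_\lk\asymp L^2d^{-3/2},\quad \nu_3\asymp L^3d^{-2}.
\]
\end{lemma}

\begin{proof}
Let
\[
S_0=\lambda^2+\sum_{m\ge3}\binom{d-1}mt^m,\qquad S_1=(d-1)t\lambda^2+\binom{d-1}2t^2\lambda .
\]
The probabilities of $x_1=\lz,\li,\lo,\lk$ are proportional to $S_0,tS_0,S_1,tS_1/\lambda$. So $x_1$ has law $\pi$ if $S_1=tS_0$, that is, if
\[
(d-2)\lambda^2+\binom{d-1}2t\lambda=\sum_{m\ge3}\binom{d-1}mt^m .
\]
This defines $\lambda>0$ as a continuous function of $t$. In the stated range of $L$ it gives $\lambda^2=(1+O(L/\sqrt d))e^L/d$. The sizes of the $\nu_j$ follow, as do
\[
d\Phi=1+L+L^2/2+O(L^2/\sqrt d),\qquad dw/2=1+L+O(L^2/\sqrt d).
\]
Since $\E_\nu m=d(\pi_\li+\pi_\lk)$ and $d\pi_\lk=2\nu_2+3\nu_3$,
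\[
H(\nu)-\tfrac d2H(\pi)=\Phi-\bigl(\E_\nu A(m)+\tfrac d2\pi_\lk\bigr)\log\lambda=\Phi-w\log\lambda .
\]
Multiplied by $d$, this is $1-L^2/2+(1+L)\log d+O(L^3/\sqrt d)$. It is positive at $L=2\log d$ and negative at $L=2\log d+2$, so it has a zero in between. At the zero, $L=\log d+\sqrt{(1+\log d)^2+1}+O(L^2/\sqrt d)$.
\end{proof}

Fix these $t$ and $\lambda$. Let $B$ be the law of $d$ independent labels, each equal to $\li$ with probability $t/(1+t)$ and to $\lz$ otherwise. Then
\begin{equation}\label{b}
\nu(\cdot\mid\text{type }*)=B(\cdot\mid m\ge4),\qquad b:=\frac{B(m\le3)}{B(m\ge4)}=O(L^3/d^2).
\end{equation}

\subsection{The labelled tree}
Let $(T,\sigma)$ be the $d$-regular tree with the following random frozen labelling. The pattern at the root has law $\nu$. Beyond a half-edge labelled $s$, the next pattern has law $\nu$ conditioned on the label $\bar s$ at the arriving half-edge, independently for different branches. Put
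\[
q=\frac{\lambda^2}{S_0},\qquad q_3=\binom{d-1}3\frac{t^3}{S_0}=O(L^3/d^2),\qquad \kappa=1-(d-1)q .
\]
Since $S_1=tS_0$, we have $(d-1)q=(1+(d-2)t/(2\lambda))^{-1}$, so $\kappa\asymp L/\sqrt d$. The type of the next vertex has the following law:
\begin{center}
\begin{tabular}{ll}
beyond $\lo$: & $1$ with probability $q$, otherwise $*$;\\
beyond $\lz$: & $0$ with probability $q$, $3$ with probability $q_3$, otherwise $*$;\\
beyond $\li$: & $2$ with probability $\kappa$, otherwise $1$;\\
beyond $\lk$: & $3$ with probability $\kappa$, otherwise $2$.
\end{tabular}
\end{center}

As $\kappa>0$, the graph $T[U]$ a.s.\ consists of the following finite pieces. The $\lk$-edges form a forest $K$ with degrees $2$ and $3$. It is made of \emph{chains}, which are paths between two type $3$ vertices with inner vertices of type $2$. The type $1$ vertices lie in finite \emph{hanging trees}, one rooted at each type $2$ vertex, and their $\li$-half-edges point towards the root. The rest consists of \emph{links}. A link is either a component of type $0$ vertices together with the edges joining it to type $3$ vertices, or a single $\lz$-edge between two type $3$ vertices.

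A link with at least two type $3$ vertices is a \emph{conflict}, and these vertices are \emph{conflicted}. A finite subtree of $K$ with at least one edge is \emph{fragile} if each of its vertices is conflicted or has all its $\lk$-edges in the subtree. A \emph{cluster} is a component of the union of all conflicts and fragile subtrees.

\begin{lemma}\label{Lfinite}
Almost surely all clusters are finite.
\end{lemma}

\begin{proof}
The expected number of type $3$ vertices reached through links from a given type $3$ vertex is at most $\eps:=dq_3/\kappa=O(L^2/\sqrt d)$. Define inductively a chain directed towards $z$ to be \emph{blocked} if $z$ is conflicted or both further chains leaving $z$ are blocked. Since $\eps+(2\eps)^2\le2\eps$, induction shows that a chain is blocked with probability at most $2\eps$. A chain in a fragile subtree is blocked in both directions.

An infinite cluster contains a ray, which moves between successive type $3$ vertices along chains or through conflicts. If it both enters and leaves $z$ along chains, then $z$ is conflicted or the third chain at $z$ is blocked. This has probability at most $3\eps$, and depends only on the side branches at $z$. The expected number of such paths with $j$ steps is thus bounded by a constant times the sum of the entries of
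\[
\begin{pmatrix}6\eps&\eps\\3&\eps\end{pmatrix}^{j-1},
\]
where rows and columns correspond to chain steps and link steps. The matrix has spectral radius $O(\sqrt\eps)<1$.
\end{proof}

\begin{lemma}\label{Lrepair}
There is a random set $R$ of type $3$ vertices, obtained equivariantly from $\sigma$ and independent i.i.d.\ variables at the vertices, such that a.s.:
\begin{enumerate}
\item[(i)] each link has at most one type $3$ vertex outside $R$;
\item[(ii)] no $\lk$-edge joins two vertices of $R$, and $K-R$ has no finite component;
\item[(iii)] $\P(z\notin R\mid\sigma)>0$ for every vertex $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a root uniformly in each cluster. Let $R$ consist of the type $3$ vertices in clusters whose first edge towards the root is a $\lz$-edge. Then (i) holds, and (iii) holds because roots are not in $R$.

All vertices of $R$ are conflicted. In a fragile subtree, only the vertex nearest to the root can belong to $R$. But a $\lk$-edge inside $R$ would be a fragile subtree with two vertices in $R$. A finite component of $K-R$, together with its $\lk$-edges to $R$, would be a fragile subtree with at least two. This proves (ii).
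\end{proof}

\begin{lemma}\label{Lunique}
Let $\sigma$ and $\sigma'$ be coupled in any way, each having the law above. Almost surely, $U(\sigma)=U(\sigma')$ implies $\sigma=\sigma'$.
\end{lemma}

\begin{proof}
Regard $K$ and $K'$ as sets of edges. Every edge of $K$ lies on a doubly infinite path in $T[U]$, and any other edge on such a path lies in a conflict of $\sigma$. The same holds for $\sigma'$. Hence $K'\setminus K$ lies in conflicts of $\sigma$, and $K\setminus K'$ lies in conflicts of $\sigma'$. In particular, $K\setminus K'$ has finite components.

Suppose that $z$ meets both $K\setminus K'$ and $K\cap K'$. In $\sigma'$ it has both a $\lz$-edge and a $\lk$-edge, so it has three edges in $K'$. At most two of them are in $K$. Therefore $z$ also meets $K'\setminus K$, and is conflicted in $\sigma$.

It follows that each component of $K\setminus K'$ is fragile in $\sigma$. So the symmetric difference $K\triangle K'$ lies in the clusters of $\sigma$, and has finite components. On the other hand, the previous paragraph and its mirror image show that $K\triangle K'$ has no leaf, since $K$ and $K'$ have none. Hence $K=K'$.

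Finally, $U$ and $K$ determine the labelling. They determine the types $2$, $3$ and $*$, and the type $1$ vertices form those components of $T[U]-V(K)$ that are adjacent to a type $2$ vertex.
\end{proof}

\section{The decycling number}\label{Spf}

\subsection{A problem with local constraints}
For a vertex set $W$ of a multigraph $G$, let $e(W)$ be the number of edges inside $W$, and put
\[
\ex(W)=\max_{Y\subseteq W}\bigl(e(Y)-|Y|\bigr),\quad \val(W)=2|W|-\ex(W),\quad M(G)=\max_W\val(W).
\]
Thus $\ex(W)$ is $e(W)-|W|$ plus the number of tree components of $G[W]$.

\begin{lemma}\label{Lred}
Under Condition \ref{C1}, $M(G_n^*)=2(n-\nabla(G_n^*))+o_p(n)$.
\end{lemma}

\begin{proof}
An induced forest $W$ has value $2|W|$. For the converse, let $\tau$ be the largest number of disjoint cycles. The expected number of cycles of each fixed length is bounded, so $\tau=o_p(n)$.

The cycle space of $G[W]$ over $\mathbb F_2$ has dimension at most $\ex(W)+\tau$. Two distinct cycles that meet have a common vertex at which they use different sets of edges, and deleting this vertex lowers the dimension by at least $2$. After at most $(\ex(W)+\tau)/2$ deletions all cycles are disjoint, and at most $\tau$ further deletions leave a forest. Hence $n-\nabla\ge(\val(W)-3\tau)/2$.
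\end{proof}

Let each vertex of $W$ cover at most one of its half-edges. Put $\chi_h=1$ if $h$ is an uncovered half-edge at a vertex of $W$, and $\chi_h=0$ otherwise. In a tree all edges can be covered, and in any other component all vertices can cover distinct edges. Therefore
\begin{equation}\label{local}
M(G)=\max\Bigl(2|W|-\sum_{\text{edges }hh'}\chi_h\chi_{h'}\Bigr),
\end{equation}
where the maximum is over $W$ and the covering.

\subsection{Proof of Theorem \ref{T1}}
In this subsection $t>0$ and $\lambda>1$ are arbitrary, and constants may depend on them and on the degree sequence. Put $\eta=t/(1+t)$ and $\vartheta=1-1/\lambda$. Choose uniformly $j$ disjoint pairs of half-edges and $l$ further half-edges, and \emph{tax} each of the latter independently with probability $\eta$. Define $M_{j,l}$ by \eqref{local}, with the $j$ pairs as edges and with an extra term $-\chi_h$ for each taxed $h$. Let $F(j,l)=\log\E\lambda^{M_{j,l}}$.

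Among the $r=N-2j-l$ unused half-edges, let $y$ be the proportion that have $\chi_h=1$ in every maximizer. All values are integers. So a new tax lowers the maximum by $1$ if it falls on such a half-edge, a new edge lowers it by $1$ if it joins two of them, and otherwise the maximum is unchanged. Writing $\langle\cdot\rangle$ for expectation tilted by $\lambda^{M_{j,l}}$, we get
\begin{align*}
F(j,l+1)-F(j,l)&=\log(1-\vartheta\eta\langle y\rangle),\\
F(j+1,l)-F(j,l)&=\log(1-\vartheta\langle y^2\rangle)+O(1/r).
\end{align*}
Now $\langle y^2\rangle\ge\langle y\rangle^2$ and $(1-\vartheta\langle y\rangle^2)(1-\vartheta\eta^2)\le(1-\vartheta\eta\langle y\rangle)^2$. Hence
\[
F(j,l+1)\ge\tfrac12F(j,l)+\tfrac12F(j+1,l)+\tfrac12\log(1-\vartheta\eta^2)-O(1/r).
\]

Iterate this along the random walk that starts at $(0,N-\lceil n^{2/3}\rceil)$, lowers $l$ at each step, and raises $j$ with probability $1/2$. Then $r$ performs a simple random walk. Stop when $l=0$ or when $r$ leaves $[\frac12n^{2/3},2n^{2/3}]$; whp the former happens first. Since $F=O(n)$ and $F$ has bounded increments,
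\[
F(0,N)\ge F(N/2,0)+\tfrac N2\log(1-\vartheta\eta^2)-o(n).
\]
Here $F(0,N)=\sum_i\log\bigl(Z_{d_i}/(1+t)^{d_i}\bigr)$ and $1-\vartheta\eta^2=Z_{\mathrm e}/(1+t)^2$. Thus $\log\E\lambda^{M(G_n^*)}\le n\Phi(t,\lambda)+o(n)$. Markov's inequality and Lemma \ref{Lred} complete the proof. \qed

\subsection{Frozen labellings of the regular graph}\label{SSfrozen}
We return to the regular case and the parameters of Lemma \ref{Lpar}. For each $n$, prescribe the number of vertices with pattern $x$ to be within a bounded distance of $n\nu(x)$, in such a way that the labels $\li$ and $\lo$ are equally many and the labels $\lk$ are even in number. (Round with an even number of type $3$ vertices, and then adjust a bounded number of patterns of type $*$.) From now on all labellings of finite graphs have these counts.

There are $e^{nH(\nu)+o(n)}$ labellings. By Stirling's formula each is frozen in $G_n^*$ with the same probability $e^{-ndH(\pi)/2+o(n)}$. So \eqref{zero} gives
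\begin{equation}\label{first}
\E\#\{\text{frozen labellings of }G_n^*\}=e^{o(n)} .
\end{equation}
The \emph{planted model} is the uniform law on pairs $(G,\sigma)$, where $G$ is a pairing and $\sigma$ is frozen in $G$. Given $\sigma$, the half-edges labelled $s$ are matched uniformly with those labelled $\bar s$. Exploring the neighbourhoods of two random vertices shows, as usual, that $(G,\sigma)$ converges locally in probability to the labelled tree of Section \ref{Sgw}. This means that the empirical law of labelled balls of each fixed radius converges.

\begin{lemma}\label{Lreal}
Let a deterministic sequence of graphs with frozen labellings $\sigma_n$ converge locally to the labelled tree. Let $C_n\subseteq U(\sigma_n)$ satisfy $\liminf|C_n|/n>0$. Along a subsequence there are sets $W_n\subseteq U(\sigma_n)$ with $\val(W_n)=wn+o(n)$ and $\liminf|W_n\cap C_n|/n>0$.
\end{lemma}

\begin{proof}
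Pass to a subsequence along which $(\sigma_n,C_n)$ has a local limit $(\sigma,C)$, and construct $R$ from $\sigma$ as in Lemma \ref{Lrepair}. The rule defining $R$ is measurable, so it can be approximated in probability by rules of bounded radius. Applying these to the finite graphs gives sets $R_n$ of type $3$ vertices such that $(\sigma_n,C_n,R_n)$ converges locally to $(\sigma,C,R)$. Put $W_n=U(\sigma_n)\setminus R_n$. The last assertion follows from (iii).

By (i), all but $o(n)$ vertices of types $0$ and $1$ lie in trees joined to the rest of $W_n$ by at most one edge. Such trees do not affect $\ex$. By (ii), what remains has $o(n)$ tree components, and its number of edges minus its number of vertices is $\nu_3n/2-2|R_n|+o(n)$. Hence
\[
\val(W_n)=2(un-|R_n|)-(\nu_3n/2-2|R_n|)+o(n)=wn+o(n). \qedhere
\]
\end{proof}

We divide the pairs of frozen labellings into three ranges, according to the value of $|U'\setminus U|/|U|$, where $U'=U(\sigma')$.

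\subsection{Close pairs}

\begin{lemma}\label{Lnear}
For every $\delta>0$ there is $\gamma>0$ such that, whp in the planted model, every set $W$ with $\delta n\le|W\setminus U|\le L^{-4}|U|$ has $\val(W)\le(w-\gamma)n$.
\end{lemma}

\begin{proof}
Let $I=W\setminus U$ and $a=|I|=\theta|U|$. Let $J\ge4a$ be the number of $\li$-half-edges at $I$. Inductively, \emph{mark} an $\lo$-half-edge if it is matched to a vertex of $I$, or to a type $1$ vertex that has a marked half-edge. Let $j_z$ be the number of marked half-edges at $z$, and put
\[
\Gamma(I)=\sum_{z\text{ of type }1}(j_z-2)^++\sum_{z\text{ of type }2}(j_z-1)^+ .
\]

The $\lk$-edges and the marked edges form a graph $F$ containing $I$. It has $n_3/2+J-a$ more edges than vertices, where $n_3$ is the number of type $3$ vertices. Its vertices of types $1,2,3$ have degrees $1+j_z$, $2+j_z$, $3$. With $R=V(F)\setminus W$ we have $|W|\le|U|+a-|R|$ and $\ex(W)\ge n_3/2+J-a-\sum_{z\in R}(\deg_Fz-1)$. Consequently
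\begin{equation}\label{valW}
\val(W)\le2|U|-n_3/2-(J-3a)+\Gamma(I).
\end{equation}
It therefore suffices to exclude sets $I$ with $\Gamma(I)\ge J-3a-2\gamma n$.

Condition on $\sigma$ and on the partners of the $\li$-half-edges at type $1$ vertices. Call the other $\lo$-half-edges \emph{stubs}; their number is $N'\sim d|U|$. For fixed $I$, the marked stubs form a uniform subset of size $J$. Put $\xi=J/N'$. Since $\E_\nu e^m\le e^{2L}$, Jensen's inequality gives $J/a=O(L+\log(1/\theta))$. Hence
\[
d\xi\le2\theta J/a=O(L^{-3}).
\]
We may instead mark the stubs independently with probability $\xi$. Exactly $J$ are then marked with probability at least $1/(N'+1)$.

Do this first on the labelled tree. The probability $y$ that an $\lo$-half-edge is marked satisfies
\[
y=(1-q)\xi+q\sum_{j\ge1}r_j,\qquad r_j=\P(\mathrm{Bi}(d-1,y)=j).
\]
Since $(d-1)q=1-\kappa$ and $\sum_jjr_j=(d-1)y$, this implies $\kappa y\le\xi$ and $\sum_{j\ge2}r_j\le d\xi$. So $\rho:=dy$ satisfies
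\begin{equation}\label{rho}
d\xi/2\le\rho\le2\theta J/(a\kappa),\qquad\rho=O(\sqrt{d\xi})=O(L^{-3/2}).
\end{equation}

Give a marking the weight $2^{-\#\{\text{marked stubs}\}}\rho^{-\Gamma}$. We claim that a hanging tree, including its root, has expected weight at most $1$. First, the expected weight of the subtree beyond an $\lo$-half-edge, on the event that this half-edge is marked, is at most $y/2$. This follows by induction on the depth. Indeed, unmarked subtrees have weight $1$, and $r_{j+1}\le\rho r_j$ for $j\ge1$, so
\[
\frac{(1-q)\xi}2+q\sum_{j\ge1}r_j2^{-j}\rho^{-(j-2)^+}\le\frac{(1-q)\xi+q(r_1+r_2)}2\le\frac y2 .
\]
At the root, with $r_j'=\P(\mathrm{Bi}(d-2,y)=j)$, the expected weight is then at most $\sum_jr_j'2^{-j}\rho^{-(j-1)^+}\le r_0'+r_1'\le1$, as claimed.

In the finite graph, the conditional expected weight factors over the components formed by the exposed edges on the vertices of types $1$ and $2$. As $a\ge\delta n$, $\rho$ is bounded below. So the logarithm of each factor is bounded in absolute value by a constant, depending on $\delta$ and $d$, times the size of the component. By local convergence, the finiteness of the hanging trees, and Jensen's inequality applied to the claim, the sum of these logarithms is whp at most $o(n)$, uniformly in $\xi$. Markov's inequality now gives
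\[
\P\bigl(\Gamma(I)\ge J-3a-2\gamma n\bigr)\le e^{o(n)}\,2^J\rho^{J-3a}\rho^{-2\gamma n}.
\]

Since $\sum_{z\notin U}L^{-m(z)}=O(n/d^2)$, the number of sets $I$ with given $a$ and $J$ is at most
\[
\frac{L^J}{a!}\Bigl(\sum_{z\notin U}L^{-m(z)}\Bigr)^a\le L^J(\theta d)^{-a}.
\]
Using \eqref{rho}, $(J/a)^a\le4^ae^{J-4a}$ and $\kappa d\asymp L\sqrt d$, we find
\[
(2L)^J\rho^{J-3a}(\theta d)^{-a}\le(2eL\rho)^{J-4a}\Bigl(\frac{128L^4}{\kappa d}\Bigr)^a\le e^{-a}\le e^{-\delta n}.
\]
Choose $\gamma$ so that $\rho^{-2\gamma}\le e^{\delta/2}$ throughout the range, and sum over $a$ and $J$.
\end{proof}

\subsection{Pairs at intermediate distance}

\begin{lemma}\label{Lmid}
Fix $c>0$ and let $d$ be large. The following hold whp in the planted model.
\begin{enumerate}
\item[(i)] Every $I\subseteq U$ with $|I|\ge L^{-4}|U|$ meets at most $\sqrt L\,|I|$ edges of $G[U]$.
\item[(ii)] If $U'$ is any vertex set with $|U'|=|U|$, and $I=U'\setminus U$ satisfies $L^{-4}\le|I|/|U|\le1-c$, then $I$ meets more than $\sqrt L\,|I|$ edges of $G[U']$.
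\end{enumerate}
\end{lemma}

\begin{proof}
The degree in $T[U]$ of a vertex of $U$ is stochastically at most $3+\mathrm{Bi}(d,2/d)$. So whp the average of $e^{\deg}$ over $G[U]$ is $O(1)$. By Jensen's inequality, $e(U)=O(|U|)$ and the sets in (i) have average degree $O(\log L)$. This proves (i).

For (ii), condition on $U$, the labels at $U$, and the edges inside $U$. Let $\P_0$ be the uniform law on completions of the pairing that add no edge inside $U$. A completion determines the labels outside $U$: the partners of $\lo$-half-edges get $\li$, and the others get $\lz$. The planted law is $\P_0$ conditioned on these labels having the prescribed pattern counts.

Under $\P_0$, these labels have the law of independent samples from $B$ conditioned on the total number of labels $\li$. By \eqref{b}, the prescribed counts thus have probability at least $(1+b)^{-n}e^{o(n)}$. Hence the planted probability of any event is at most $e^{bn+o(n)}$ times its $\P_0$-probability.

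Fix $U'$, with $a=|I|=\theta|U|$. Under $\P_0$, expose one at a time the partners of the unmatched half-edges at $I$, and call a step a \emph{hit} if the partner is at $U'$. Each available half-edge is chosen with probability at least $(1-O(u))/(dn)$. As long as there have been at most $a\sqrt L$ hits, we can continue for $da-a\sqrt L$ steps, and at step $j$ at least $(1-o_d(1))d|U|-j$ half-edges give a hit. The resulting lower bounds for the probabilities of a hit have sum
\[
(1-o_d(1))\,a\,du\,(1-\theta/2)=(2-\theta-o_d(1))\,a\log d .
\]
By a Chernoff bound, the probability of at most $a\sqrt L$ hits is at most $d^{-(2-\theta-o_d(1))a}$.

There are at most $\binom{|U|}a\binom na\le d^{(1+o_d(1))a}$ choices of $U'$. So the $\P_0$-probability that (ii) fails is at most $\sum_ad^{-ca/2}$, summed over $a\ge L^{-4}|U|$. Since $b=o_d(1)L^{-4}u$, this is exponentially small even after multiplication by $e^{bn+o(n)}$.
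\end{proof}

\subsection{Distant pairs}
In this range no additive error can be tolerated, because independent labellings give equality in the following lemma.

\begin{lemma}\label{Lfar}
There is $c>0$ such that the following holds for large $d$. Let $P$ be a law on pairs of patterns $(x,x')$ with both marginals $\nu$, invariant under permutations of the $d$ coordinates. Suppose that
\[
P(\text{neither pattern has type }*)\le cu,
\]
and that the law $P_1$ of $(x_1,x_1')$ is invariant under $(s,s')\mapsto(\bar s,\bar s')$. Then, with $Q=\nu\otimes\nu$ and $Q_1=\pi\otimes\pi$,
\[
D(P\|Q)\ge\tfrac d2D(P_1\|Q_1).
\]
\end{lemma}

\begin{proof}
We take $c\le1/50$. The implicit constants below do not depend on $c$, once $d$ is large.

\emph{Step 1: classes.} Call a coordinate \emph{shared} if both its labels lie in $\{\li,\lk\}$. Sort the pairs $(x,x')$ into classes $\omega$ by their two types and, if neither type is $*$, also by the number of shared coordinates. Classes of the latter kind are \emph{inner}. There are boundedly many classes, and each inner class is a single orbit under permutations. With $\varphi(r)=r\log r-r+1$, put
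\[
\Delta=\sum_{\omega\text{ inner}}|P(\omega)-Q(\omega)|,\qquad
\Din=\sum_{\omega\text{ inner}}Q(\omega)\,\varphi\bigl(P(\omega)/Q(\omega)\bigr).
\]
Then $\Delta\le cu+u^2\le2ct$. As $P$ and $Q$ have the same marginals, $|P(\omega)-Q(\omega)|\le\Delta$ for every class. Our errors will be measured by
\[
\eps=\min(1,\Delta/\nu_2),\qquad\cR=d\Delta^2+\eps\Delta .
\]
Note that $\nu_2\eps^2\le\cR$.

We have $|r-1|\log(1+|r-1|)=O(\varphi(r))$, so Jensen's inequality gives $\Delta\log(1+\Delta/u^2)=O(\Din)$. By concavity,
\[
\frac{\Delta}{\log(1+\Delta/u^2)}\le\frac{2ct}{\log(1+2ct/u^2)}=O(c/d),\qquad
\eps\le\frac{\log(1+\Delta/u^2)}{\log(1+\nu_2/u^2)} .
\]
Since $\nu_2/u^2\asymp\sqrt d$, it follows that
\begin{equation}\label{Rsmall}
\cR=O(c+1/L)\,\Din .
\end{equation}

Write $\delta=P_1-Q_1$, $r=P_1/Q_1$ and $\zeta=\pi_\lk\asymp\nu_2/d$. The label pairs $\lo\lo,\lo\lk,\lk\lo,\lk\lk$ occur only in inner classes, and the last three occur at most three times. The symmetry of $P_1$ therefore gives
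\[
|\delta_{\li\li}|\le\Delta,\qquad|\delta_{\li\lk}|,\ |\delta_{\lk\li}|,\ |\delta_{\lk\lk}|\le\min(\zeta,3\Delta/d)=O(\eps\zeta).
\]
Also $dP_1(\lo\li)\le3Lu+\E_\nu(m;\,m>3L)=O(Lu)$, so $r_{\li\lo}=r_{\lo\li}=O(1)$.

\emph{Step 2: a test function.} Let $\beta=\sqrt{r_{\li\lo}}-1$ and $\gamma=\sqrt{r_{\lk\lk}}-1$. Define $h$ on $\{\li,\lo,\lk\}^2$, with rows and columns in this order, by
\[
h=\begin{pmatrix}r_{\li\li}-1&\beta&r_{\li\lk}-1\\ \beta&0&0\\ r_{\lk\li}-1&0&\gamma\end{pmatrix}.
\]
Extend it by $h_{\lz s}=-th_{\li s}$, $h_{s\lz}=-th_{s\li}$ and $h_{\lz\lz}=t^2h_{\li\li}$. Put $g=1+h$, and let $\bar g,\bar h$ be these functions evaluated at $(\bar s,\bar s')$. Then $g\ge0$ and $g\bar g=r$ on $\{\li,\lo,\lk\}^2$. Step 1 gives
\begin{equation}\label{hbounds}
t^2|h_{\li\li}|\le2\Delta,\qquad th_{\li\lk},\,th_{\lk\li}=O(\eps),\qquad\beta=O(1),\qquad1+\gamma\le\zeta^{-1/2}.
\end{equation}
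Moreover $P_1(\li\lk)=P_1(\lo\lk)\le\zeta/2$, so $th_{\li\lk}\le1/(2\pi_\lz)$, and likewise for $h_{\lk\li}$. Hence $g\ge1/3$ on pairs containing a $\lz$. In particular $g>0$ on the support of $P_1$.

Let
\[
X=\prod_jg(x_j,x_j'),\qquad Y=\sum_jh(x_j,x_j'),\qquad S=\sum_j|h(x_j,x_j')|,
\]
and let $\E_\omega$ be expectation under $Q(\cdot\mid\omega)$. The chain rule and the variational formula for relative entropy give
\[
D(P\|Q)\ge\Din+\E_P\log X-\sum_\omega P(\omega)\log\E_\omega X.
\]
Therefore
\begin{equation}\label{split}
D(P\|Q)-\tfrac d2D(P_1\|Q_1)\ge\Din-\tfrac d2\mathcal E-\sum_\omega V_\omega,
\end{equation}
where
\begin{align*}
\mathcal E&=D(P_1\|Q_1)-2\E_{P_1}\log g+2\E_{Q_1}h,\\
V_\omega&=P(\omega)\log\E_\omega X-Q(\omega)\E_\omega Y .
\end{align*}

\emph{Step 3: the edge term.} By symmetry,
\[
\mathcal E=\E_{Q_1}\Bigl(r\log\frac r{g\bar g}-r+g\bar g\Bigr)-\E_{Q_1}(h\bar h).
\]
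The first integrand vanishes on $\{\li,\lo,\lk\}^2$, and elsewhere it is at most $9(r-g\bar g)^2$. The rows and columns of $\delta$ sum to zero, so
\begin{align*}
r_{\li\lz}&=1-th_{\li\li}-t(r_{\li\lo}-1)-\delta_{\li\lk}/(\pi_\li\pi_\lz),\\
(g\bar g)_{\li\lz}&=(1-th_{\li\li})(1-t\beta).
\end{align*}
Thus $r-g\bar g=O(t|\beta|+\eps\zeta/t)$ at $\li\lz$, and likewise at $\lo\lz,\lz\li,\lz\lo$. In the same way, it is $O(\eps)$ at $\lk\lz$ and $\lz\lk$, and $O(\Delta+t^2|\beta|)$ at $\lz\lz$. The first expectation is hence $O(t^3\beta^2+\zeta\eps^2+\Delta^2)$.

Further, $\E_{Q_1}(h\bar h)\ge2\pi_\li^2\beta^2+\zeta^2\gamma^2-O(t|\beta|\Delta)$. Splitting the last term by the inequality of arithmetic and geometric means, we obtain
\begin{equation}\label{edge}
\tfrac d2\mathcal E\le-\tfrac12dt^2\beta^2-\tfrac12d\zeta^2\gamma^2+O(\cR).
\end{equation}

\emph{Step 4: inner classes.} By \eqref{hbounds}, the unshared coordinates contribute $O(\Lambda)$ to $S$, where $\Lambda=L|\beta|+d\Delta+\eps$. Suppose that $\omega$ has $j$ shared coordinates. They all carry the same label pair, at which $h$ has some value $h_\omega$. Use $\log g\le h$ at the unshared coordinates. At the shared ones, use Young's inequality $\varrho a\le\frac34(\varphi(\varrho)+e^{4a/3}-1)$ with $\varrho=P(\omega)/Q(\omega)$ and $a=j\log(1+h_\omega)$. This gives
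\[
V_\omega\le O(\Delta\Lambda)+\tfrac34Q(\omega)\varphi(\varrho)+Q(\omega)f_j(h_\omega),
\]
where $f_j(h)=\frac34((1+h)^{4j/3}-1)-jh$. Here $f_0=0$. Since $f_1''$ is decreasing, $f_1(h)\le f_1(-1)h^2=h^2/4$ for $h\ge-1$.

If the shared pair is $\li\li$, $\li\lk$ or $\lk\li$, then $j=1$, and $Q(\omega)h_\omega^2$ is at most a constant times one of
\begin{equation}\label{shared}
\nu_1^2h_{\li\li}^2/d=O(\cR),\qquad\nu_1\nu_2(h_{\li\lk}^2+h_{\lk\li}^2)/d=O(\cR).
\end{equation}
The classes with shared pair $\lk\lk$ and $j=1,2,3$ have total $Q$-mass at most $d\zeta^2$, $O(\nu_2^2/d^2)$ and $O(\nu_3^2/d^3)$, respectively. By \eqref{hbounds}, $f_2(\gamma)=O(\zeta^{-1/3}\gamma^2)$ and $f_3(\gamma)=O(\zeta^{-1}\gamma^2)$. As $\zeta\asymp L^2d^{-5/2}$, these classes contribute at most $(\frac14+O(d^{-1/6}))d\zeta^2\gamma^2$ to $\sum Q(\omega)f_j(h_\omega)$. Finally, $\Delta\Lambda=dt|\beta|\Delta+\cR$. Altogether,
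\begin{equation}\label{inner}
\sum_{\omega\text{ inner}}V_\omega\le\tfrac34\Din+\tfrac14dt^2\beta^2+\tfrac12d\zeta^2\gamma^2+O(\cR).
\end{equation}

\emph{Step 5: the other classes.} The extension of $h$ was chosen so that $X-1$ and $Y$ have mean zero when either argument has law $B$ and the other is fixed. By \eqref{b}, averaging such a function over type $*$ gives $-b$ times its average under $B^-=B(\cdot\mid m\le3)$.

Let $\omega$ have types $(*,j)$ with $j\le3$, and let $\E^-$ refer to $B^-\otimes\nu(\cdot\mid\text{type }j)$. Since $h\ge-1$,
\[
X\ge\Bigl(1-\sum h^-\Bigr)\Bigl(1+\sum h^+\Bigr)\ge1+Y-S^2.
\]
Using $\log\E_\omega X\le\E_\omega(X-1)$ and $P(\omega)\le\nu_j$, we get
\[
V_\omega\le b\bigl(\Delta\E^-S+\nu_j\E^-S^2\bigr)\le b\Delta^2/\nu_j+2b\nu_j\E^-S^2 .
\]
The unshared coordinates again contribute $O(\Lambda)$ to $S$, and there is a shared coordinate with probability $O(1/d)$. So $\E^-S^2=O(\Lambda^2+h_\omega^2/d)$, where $h_\omega$ is $0,h_{\li\li},h_{\li\lk},h_{\li\lk}$ for $j=0,1,2,3$. Now $b=O(\nu_j)$, $b\le\nu_1$ and $b\nu_j=O(L^4/d^3)$. Together with \eqref{shared}, this gives
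\begin{equation}\label{mixed}
V_\omega\le o_d(1)\,dt^2\beta^2+O(\cR).
\end{equation}
The types $(j,*)$ are symmetric.

Let $\omega$ have types $(*,*)$, and let $\E^-$ now refer to $B^-\otimes B^-$. Then
\[
V_\omega\le b^2\bigl(\E^-|X-1-Y|+\Delta\E^-S\bigr).
\]
Put $y=dt^2|h_{\li\li}|\le2d\Delta\le4cL$. The unshared coordinates contribute at most $2y$ to $S$, and each shared one contributes at most $dy$. There are $j\le3$ shared coordinates with probability $O(d^{-j})$. Hence $\E^-S=O(y)$. Also, $|X-1-Y|$ is at most the sum of the terms of degree at least two in the power series of $e^{2y}(1+dy)^j$. So $\E^-|X-1-Y|=O(y^2e^{5y})=O(dy^2)$. Thus $V_\omega\le O(b^2d^3\Delta^2)=O(\cR)$.

Inserting this, \eqref{edge}, \eqref{inner} and \eqref{mixed} into \eqref{split} yields
\[
D(P\|Q)-\tfrac d2D(P_1\|Q_1)\ge\tfrac14\Din-O(\cR).
\]
By \eqref{Rsmall}, this is non-negative if $c$ is small and $d$ is large.
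\end{proof}

\subsection{Proofs of Theorem \ref{T2} and Corollary \ref{Cor}}
Take $c$ from Lemma \ref{Lfar}. By a diagonal argument there are sets $\mathcal G_n$ of pairs $(G,\sigma)$, with planted probability tending to one, such that every sequence of pairs from these sets has the following properties. It converges locally to the labelled tree. It satisfies the conclusions of Lemma \ref{Lmid}. For each $\delta>0$, it satisfies the conclusion of Lemma \ref{Lnear} for all large $n$.

Let $\mathcal N$ be the number of $\sigma$ with $(G_n^*,\sigma)\in\mathcal G_n$. By \eqref{first}, $\E\mathcal N=e^{o(n)}$. We bound the number of pairs $(\sigma,\sigma')$ counted by $\mathcal N^2$, according to $\theta=|U'\setminus U|/|U|$.

Suppose first that $\theta>1-c$. Let $P$ be the joint empirical law of the patterns, and $P_1$ that of the labels. The law $P_1$ must have the symmetry required in Lemma \ref{Lfar}. By Stirling's formula, the expected number of pairs of frozen labellings with a given $P$ is at most
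\[
\exp\bigl(nH(P)-\tfrac d2nH(P_1)+o(n)\bigr).
\]
There are polynomially many $P$. Averaging $P$ over permutations of the coordinates preserves $P_1$ and does not decrease $H(P)$. Every limit of the averaged laws satisfies the hypotheses of Lemma \ref{Lfar}, and for such a limit \eqref{zero} gives
\[
H(P)-\tfrac d2H(P_1)=-D(P\|Q)+\tfrac d2D(P_1\|Q_1)\le0 .
\]
So these pairs contribute at most $e^{o(n)}$ to $\E\mathcal N^2$.

There are no pairs with $L^{-4}\le\theta\le1-c$, by Lemma \ref{Lmid}(ii) for $\sigma$ and Lemma \ref{Lmid}(i) for $\sigma'$.

Finally, consider any sequence of pairs with $\theta<L^{-4}$. If $|U'\setminus U|/n$ were bounded away from zero along a subsequence, Lemma \ref{Lreal} for $\sigma'$ would give sets $W\subseteq U'$ of value $wn+o(n)$ with $|W\setminus U|/n$ bounded away from zero. This contradicts Lemma \ref{Lnear} for $\sigma$. As $|U|=|U'|$, every subsequential local limit of the pairs therefore has $U=U'$, and by Lemma \ref{Lunique} it has $\sigma=\sigma'$. So $\sigma$ and $\sigma'$ differ at $o(n)$ vertices. This bound is uniform, since the sequence was arbitrary. Each $\sigma$ is thus in at most $e^{o(n)}$ such pairs.

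We conclude that $\E\mathcal N^2\le e^{o(n)}$, and the Cauchy--Schwarz inequality gives $\P(\mathcal N>0)\ge e^{-o(n)}$. By Lemma \ref{Lreal} with $C_n=U$, the event $\mathcal N>0$ implies $M(G_n^*)\ge wn-o(n)$.

Switching two edges changes $M$ by at most $2$. By Azuma's inequality for pairings \cite[Theorem 2.19]{Wormald}, $\P(|M-\E M|>\eps n)$ is therefore exponentially small in $n$, for each $\eps>0$. It follows that $\E M\ge wn-o(n)$, and that $M\ge wn-o_p(n)$. Lemma \ref{Lred} now gives
\[
\nabla(G_n^*)/n\le1-w/2+o_p(1).
\]
By \eqref{zero} and \eqref{vstar}, $1-w/2\le v_*$. Together with Theorem \ref{T1}, this shows that $v_*=1-w/2$ and that $\nabla/n\pto v_*$. The expansion \eqref{expansion} is then part of Lemma \ref{Lpar}. This proves Theorem \ref{T2}.

For the corollary we use two results of \cite{JT}. First, a forest on at most $n$ vertices can be broken into components of size at most $C$ by at most $n/(C+1)$ deletions \cite[Lemma 2]{JT}. Hence every $v>v_*$ is sufficient.

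Second, for every $\eps>0$ there is $\delta>0$ such that the following holds whp in the random $d$-regular graph \cite[Theorem 1]{JT}: if $s$ deletions can leave components of size at most $\delta n$, then $s+\eps n$ deletions can leave components of size at most $1/\delta$. Such components contain $o_p(n)$ cycles in all, so $s\ge\nabla(G_n)-\eps n-o_p(n)$. Hence every $v<v_*$ is insufficient. \qed

\end{document}
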